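\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\sf Local density of superintegrable metrics on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Riemannian metric on a surface is {\it superintegrable} if its geodesic flow has three functionally independent first integrals that are polynomial in the momenta. A generic metric has no polynomial integral besides the functions of the energy, even locally. We prove that this absence of integrals is never locally stable: on a fixed disc around any point, every smooth metric is a $C^\infty$ limit of real-analytic superintegrable metrics in its conformal class. In particular, the closure of the set of superintegrable conformal metrics on a disc has non-empty interior. The proof encodes a metric by a Lagrangian annulus in the complex sphere and approximates this annulus by images of the real sphere under polynomial automorphisms.
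\end{abstract}

\section{Introduction}

A {\it polynomial integral} of a Riemannian metric is a first integral of its geodesic flow that is polynomial in the momenta. On a surface, one polynomial integral independent of the energy $H$ makes the flow Liouville integrable. Two further independent ones, the largest possible number, make the metric {\it superintegrable}. Surfaces of constant curvature are the basic examples. We refer to \cite{MPW} for a survey and to \cite{BKM,BMMT} for problems in this area.

Superintegrable metrics have mostly been found by classification in low degree or in the presence of a symmetry. Koenigs treated quadratic integrals \cite{Ko}, Matveev and Shevchishin treated a linear and a cubic integral \cite{MS}, and Valent obtained surfaces of revolution with integrals of higher degree \cite{Va}. Metrics with a single integral of high degree are more plentiful: they exist locally \cite{Ten}, they are governed by systems of hydrodynamic type \cite{BM}, and Kiyohara constructed smooth ones on the sphere \cite{Ki}.

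In the opposite direction, an integral of a given degree imposes differential relations on the metric \cite{Kr}. Kruglikov and Matveev proved that a generic metric has no non-trivial polynomial integral of any degree, even locally \cite{KM}. Their theorem says that the integrable metrics form a meagre set. It leaves open whether this set is locally dense, or whether some metrics are {\it stably} non-integrable, so that no small perturbation has an integral of any degree. We know of no earlier density theorem, even for a single integral.

The aim of this paper is to settle this question on surfaces. Theorem \ref{th:main} shows that every smooth conformal metric on the closed unit disc that is close enough to the Euclidean one is a $C^\infty$ limit of real-analytic superintegrable metrics. After rescaling, this applies to every smooth metric near every point, on a disc that does not depend on the accuracy of the approximation (Corollary \ref{cor:local}). Hence no continuous local invariant can obstruct integrability, or superintegrability, in all degrees at once.

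More precisely, each approximating metric has three integrals of a common odd degree $N$ satisfying
$$
F_1^2+F_2^2+F_3^2=(2H)^N .
$$
After division by a power of $H$ they span $\mathfrak{so}(3)$, with a multiple of the energy as Casimir function. They are obtained by transporting the angular momenta of the round sphere with a polynomial symplectic automorphism of the complex sphere.

Our method combines three known tools. LeBrun and Mason described Zoll metrics by holomorphic discs with boundary on a Lagrangian surface \cite{LM}; Section 3 is a local form of their construction. Fibrewise holomorphic solutions of transport equations come from the work of Pestov, Salo and Uhlmann \cite{PU,SU}. They were organised into twistor spaces and blow-down maps by Bohr, Monard and Paternain \cite{BMP,BP}, and Proposition \ref{prop:ab} is a variant of the maps of \cite{BMP}. The approximation of flows by compositions of shears is due to Anders\'en and Lempert \cite{AL} and to Forstneri\v c and Rosay \cite{FR}; see \cite{Var} for its extension to manifolds. What we add is a symplectic normalisation of the blow-down map that is valid for smooth metrics (Theorem \ref{th:Darboux}), and the use of shears to produce two independent integrals at once.

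The paper is organised as follows. Section 2 fixes the notation. Section 3 recovers a metric and its integrals from a Lagrangian annulus. Section 4 proves that every nearly Euclidean metric arises in this way. Section 5 approximates the annulus and deduces the density theorem. Section 6 lists some questions that remain open, and the Appendix proves a solvability lemma.

\section{Basic concepts and notation}

We write $D_r=\{x\in\C:|x|\le r\}$ and $\Delta=\{\mu\in\C:|\mu|\le1\}$. Subscripts $x,\bar x,\mu$ denote Wirtinger derivatives. A function of $\mu$ is {\it even} or {\it odd} according to its behaviour under $\mu\mapsto-\mu$.

\subsection{Geodesic flows in isothermal coordinates}

Let $g_\sigma=e^{2\sigma}|dx|^2$, where $\sigma$ is smooth and real. Its unit tangent vectors are $e^{-\sigma}\mu$ with $\mu=e^{i\tau}$, so the unit tangent bundle of $D_r$ is $D_r\times\partial\Delta$. The geodesic vector field is
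\begin{equation}\label{eq:X}
X=e^{-\sigma}\left(\mu\,\partial_x+\mu^{-1}\partial_{\bar x}+i(\mu\sigma_x-\mu^{-1}\sigma_{\bar x})\,\partial_\tau\right).
\end{equation}
Consider the one-form
$$
\alpha_\sigma=e^{\sigma}\left(\mu^{-1}dx+\mu\,d\bar x\right).
$$
On the unit tangent bundle it is twice the canonical contact form. There $d\alpha_\sigma$ is real, has rank two, and has kernel spanned by $X$.

Let $N$ be odd. A real function $\sum c_k(x)\mu^k$, where $k$ runs over the odd integers with $|k|\le N$, is the restriction to the unit tangent bundle of a homogeneous polynomial of degree $N$ in the momenta. If the function is annihilated by $X$, this polynomial is a polynomial integral.

\subsection{Fibrewise holomorphic functions}

Let $\mathcal H_r$ be the space of smooth functions on $D_r\times\Delta$ that are holomorphic in $\mu$. On their boundary values, $\mu e^\sigma X$ acts as
$$
\Xi=\partial_{\bar x}+\mu^2\partial_x+B\,\partial_\mu,\qquad B=\mu(\sigma_{\bar x}-\mu^2\sigma_x).
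$$
We put
$$
\mathcal O_r=\{f\in\mathcal H_r:\Xi f=0\},\qquad \lambda^1=dx-\mu^2d\bar x,\qquad \lambda^2=d\mu-B\,d\bar x .
$$
A smooth function $f$ lies in $\mathcal O_r$ exactly when $df$ is a combination of $\lambda^1$ and $\lambda^2$. In that case $df=f_x\lambda^1+f_\mu\lambda^2$. For $|\mu|<1$, the forms $\lambda^1,\lambda^2$ and their conjugates are a coframe. Differentiating $\alpha_\sigma$ gives
\begin{equation}\label{eq:dalpha}
d\alpha_\sigma=e^\sigma\mu^{-2}\,\lambda^1\wedge\lambda^2\qquad(\mu\neq0).
\end{equation}

We fix a continuous linear operator extending real functions $\sigma\in C^\infty(D_1)$ to smooth functions on $\C$ supported in $D_2$ \cite{Se}, and use it without further mention. The next lemma is a version, uniform in the metric, of the existence of holomorphic integrating factors \cite{SU}. Its proof is given in the Appendix.

\begin{lemma}\label{lem:solve}
For every $m$ there are $l$, $C$ and a neighbourhood of $0$ in $C^\infty(D_1)$ with the following property. If $\sigma$ lies in this neighbourhood and $f\in\mathcal H_9$ is odd, then there is an odd $v\in\mathcal H_8$ with $\Xi v=f$ and $\|v\|_{C^m}\le C\|f\|_{C^l}$.
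\end{lemma}

\subsection{Lagrangian annuli}

On $\C^*\times\C$, with coordinates $(a,b)$, consider
$$
\Omega=\frac{db\wedge da}{a^2}=d\left(\frac{db}{a}\right),\qquad \iota(a,b)=(-a,b).
$$
We also use the complex coordinates $\phi=\phi_1+i\phi_2$ (modulo $2\pi$) and $y=y_1+iy_2$ defined by $a=e^{i\phi}$ and $b=iya$. In these coordinates,
$$
\Omega=d\phi\wedge dy,\qquad \iota(\phi,y)=(\phi+\pi,-y),\qquad \Im\Omega=d(\phi_2\,dy_1-y_2\,d\phi_1).
$$
Thus $\C^*\times\C$ is the cotangent bundle of the real cylinder with coordinates $(\phi_1,y_1)$. {\it Lagrangian} will always refer to $\Im\Omega$. A function $f$ on $\C^*\times\C$ or on the cylinder is {\it odd} if $f\circ\iota=-f$.

Let $A_r=(\R/2\pi\mathbb Z)\times[-r,r]$. Every odd real function $h$ on $A_r$ defines an $\iota$-invariant Lagrangian annulus
$$
P_h=\left\{\phi_2=h_y(\phi_1,y_1),\quad y_2=-h_\phi(\phi_1,y_1)\right\}.
$$
Conversely, every $\iota$-invariant Lagrangian graph over $A_r$ has this form. Indeed, the form $\phi_2dy_1-y_2d\phi_1$ is closed on the graph. It changes sign under $\iota$, while $\iota$ acts trivially on $H_1(A_r)$. It is therefore exact, and it has a unique odd primitive $h$.

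\section{Metrics defined by holomorphic discs}

This section explains how an annulus $P_h$ determines a metric, and how algebraic equations of $P_h$ turn into polynomial integrals.

\subsection{Example: the Euclidean plane}

For $\sigma=0$ the functions
\begin{equation}\label{eq:flat}
a=\mu,\qquad b=x-\mu^2\bar x
\end{equation}
are annihilated by $\Xi$. For each $x$ they define a holomorphic disc. On its boundary, $\phi=\tau$ is the direction of a straight line and $y=2\Im(x/\mu)$ is a multiple of its angular momentum. Hence the boundary lies on the real cylinder $P_0$, which is the space of oriented lines. The Laurent polynomials $a+a^{-1}$, $i(a-a^{-1})$ and $y$ are real on $P_0$, and they give the three linear integrals of the plane.

\subsection{Disc families and their main properties}

Let $E$ be the real Banach space of pairs $(u,v)$ of functions of class $C^{1,1/2}$ on $\Delta$, holomorphic in the interior, with $u$ even, $u(0)$ real and $v$ odd. To $x\in\C$ and $(u,v)\in E$ we attach the disc
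\begin{equation}\label{eq:disc}
a=\mu e^{u},\qquad b=a\left(xe^{-u(0)}\mu^{-1}-\mu\bar x+v\right).
\end{equation}
Here $a$ is odd, $b$ is even and $b(0)=x$.

\begin{definition}
Let $h$ be a smooth odd function on $A_3$. A {\it disc family} for $h$ is a smooth map $D_1\ni x\mapsto(u,v)\in E$ such that the boundary of every disc \eqref{eq:disc} lies in $P_h$. Its {\it conformal factor} is $\sigma(x)=-u(x,0)$. We write $\beta(x,\mu)=(a,b)$.
\end{definition}

\begin{proposition}\label{prop:metric}
Consider a disc family for $h$ with conformal factor $\sigma$.
\begin{enumerate}
\item The map $\beta\colon D_1\times\partial\Delta\to P_h$ satisfies $\beta^*\Omega=d\alpha_\sigma$. It is a submersion, and it is constant along the geodesics of $g_\sigma$.
\item Let $f\in\C[a,a^{-1},y]$ be odd and real on $P_h$. Then, for all large odd $N$, the function $f\circ\beta$ is the restriction of a homogeneous polynomial integral of $g_\sigma$ of degree $N$.
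\end{enumerate}
\end{proposition}

\begin{proof}
Near $\mu=0$ we have $b=x+O(\mu^2)$ and $a^{-1}=e^\sigma\mu^{-1}+O(\mu)$. Hence $a^{-1}db-\alpha_\sigma$ has no pole at $\mu=0$, and
$$
\Theta:=\beta^*\Omega-d\alpha_\sigma=c_0\,dx\wedge d\bar x+(c_1\,dx+c_2\,d\bar x)\wedge\frac{d\mu}{\mu},
$$
where the $c_i$ are holomorphic in $\mu$ and continuous on $\Delta$. They are odd, because $\Theta$ changes sign under $\mu\mapsto-\mu$. Since $P_h$ is Lagrangian, $\Theta$ is real on $D_1\times\partial\Delta$. This means that $c_0$ is imaginary and $c_2=-\bar c_1$ on $\partial\Delta$. So the $c_i$ are constant in $\mu$, and being odd they vanish.

On $D_1\times\partial\Delta$ the differential of $\beta$ has rank at most two. Its kernel is contained in $\ker d\alpha_\sigma=\R X$. The two kernels therefore coincide, which proves (1).

In (2), $f\circ\beta$ is odd and holomorphic for $0<|\mu|<1$, with a pole of order bounded independently of $x$. It is continuous and real on $\partial\Delta$. By Schwarz reflection it is an odd Laurent polynomial in $\mu$ of bounded degree. By (1) it is annihilated by $X$, and Section 2.1 applies.
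\end{proof}

\begin{proposition}\label{prop:stable}
There is $\varepsilon_0>0$ with the following property. Suppose that $\|h\|_{C^5(A_3)}<\varepsilon_0$ and that $h$ has a disc family with $\sup_x\|(u,v)\|_E<\varepsilon_0$ and conformal factor $\sigma$. Let $h_j$ be odd and real-analytic, with $h_j\to h$ in $C^\infty(A_3)$. Then, for large $j$, the function $h_j$ has a disc family that is real-analytic in $x$, and the conformal factors $\sigma_j$ converge to $\sigma$ in $C^\infty(D_1)$.
\end{proposition}

\begin{proof}
On the boundary of \eqref{eq:disc}, put $q=(\phi_1,y_1)=(\tau+\Im u,\ \Im(b/a))$. For small $(u,v)$ and $x$ near $D_1$, the point $q$ stays in a compact subset of the interior of $A_3$. The boundary condition reads $\mathcal N(x,h,u,v)=0$, where
$$
\mathcal N=\Big(\Re u+h_y(q),\quad \Re\big(v+(e^{-u(0)}-1)x\mu^{-1}\big)-h_\phi(q)\Big).
$$
This map takes values in the space $E'$ of pairs consisting of an even and an odd real function of class $C^{1,1/2}$ on $\partial\Delta$. It is of class $C^k$ in all its arguments when $h$ varies in $C^{k+4}(A_3)$. For a fixed real-analytic $h$ it is real-analytic in $(x,u,v)$.

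At $h=0$ and $(u,v)=0$, the derivative of $\mathcal N$ with respect to $(u,v)$ is
$$
(u,v)\longmapsto\big(\Re u,\ \Re(v-u(0)x\mu^{-1})\big).
$$
By the Schwarz formula and Privalov's theorem it is an isomorphism $E\to E'$, uniformly for $x\in D_1$. If $\varepsilon_0$ is small, the derivative is therefore invertible along the given family.

The implicit function theorem and the compactness of $D_1$ now give, for every $k$, a solution of class $C^k$ in $(x,h')$ for $x$ near $D_1$ and $h'$ near $h$ in $C^{k+4}$. By local uniqueness, these solutions agree with each other and, for $h'=h$, with the given family. Hence $\sigma_j\to\sigma$ in every $C^k(D_1)$. The analytic implicit function theorem gives analyticity in $x$.
\end{proof}

\section{The Lagrangian annulus of a nearly Euclidean metric}

We now reverse the construction. Throughout this section we use Lemma \ref{lem:solve} with $m=10$. An object depending on $\sigma$ is called {\it small} in a given norm if that norm tends to zero as $\sigma\to0$ in $C^\infty(D_1)$. The symbol $o(1)$ denotes a uniformly small function. All statements concern $\sigma$ sufficiently close to $0$.

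\subsection{Holomorphic coordinates}

\begin{proposition}\label{prop:ab}
There are an odd $a\in\mathcal O_8$ and an even $b\in\mathcal O_8$ such that $a/\mu-1$ and $b-(x-\mu^2\bar x)$ are small in $C^{10}$, and
\begin{equation}\label{eq:norm}
a/\mu=e^{-\sigma},\qquad b=x\qquad\text{on }\{\mu=0\}.
\end{equation}
\end{proposition}

\begin{proof}
A direct calculation gives
\begin{align*}
\Xi(e^\sigma\mu^{-1})&=2\mu\sigma_xe^\sigma,\\
\Xi(xe^\sigma\mu^{-1}-\mu\bar x)&=\mu(e^\sigma-1)+2\mu x\sigma_xe^\sigma-\bar xB .
\end{align*}
Both right-hand sides are odd polynomials in $\mu$, small in every $C^l$. By Lemma \ref{lem:solve} they equal $\Xi v_1$ and $\Xi v_2$, where $v_1,v_2\in\mathcal H_8$ are odd and small in $C^{10}$. The functions
$$
a=\frac{\mu}{e^\sigma-\mu v_1},\qquad b=\frac{xe^\sigma-\mu^2\bar x-\mu v_2}{e^\sigma-\mu v_1}
$$
have the required properties.
\end{proof}

We have $db\wedge da=J\,\lambda^1\wedge\lambda^2$, where $J=b_xa_\mu-b_\mu a_x=1+o(1)$. Thus $(a,b)$ is a local diffeomorphism on $U=\{|x|<8,\ |\mu|<1\}$. A smooth function on $D_8\times\Delta$ belongs to $\mathcal O_8$ exactly when, on $U$, it is locally a holomorphic function of $(a,b)$. Its holomorphic derivatives are
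\begin{equation}\label{eq:der}
\partial_af=(f_\mu b_x-f_xb_\mu)/J,\qquad \partial_bf=(f_xa_\mu-f_\mu a_x)/J .
\end{equation}
These expressions are smooth up to $|\mu|=1$, so $\partial_a$ and $\partial_b$ preserve $\mathcal O_8$.

By \eqref{eq:dalpha},
\begin{equation}\label{eq:rho}
d\alpha_\sigma=\rho\,\frac{db\wedge da}{a^2},\qquad \rho=\frac{e^\sigma(a/\mu)^2}{J}.
\end{equation}
The function $\rho$ is smooth and even, it equals $1$ on $\{\mu=0\}$, and $\rho-1$ is small in $C^9$. Differentiating \eqref{eq:rho} gives $d\rho\wedge db\wedge da=0$, so $\rho\in\mathcal O_8$.

\subsection{Symplectic normalisation}

Our goal is to replace $\rho$ by $1$. Since $\sigma$ is only smooth, $\rho$ need not extend holomorphically beyond $U$. We therefore integrate it along a flow that stays inside $U$. Let $\Phi_t$ be the local flow on $U$ defined by
\begin{equation}\label{eq:flow}
\dot a=-a,\qquad \dot b=-2b .
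\end{equation}

\begin{lemma}\label{lem:flow}
On $U'=\{|x|<3,\ |\mu|<1\}$, the flow $\Phi_t$ is defined for all $t\ge0$.
\end{lemma}

\begin{proof}
Solving \eqref{eq:flow} for the values of $\lambda^1$ and $\lambda^2$ on the velocity, we find
\begin{align*}
\dot x-\mu^2\dot{\bar x}&=(ab_\mu-2ba_\mu)/J=-2x+o(1),\\
\dot\mu-B\dot{\bar x}&=(2ba_x-ab_x)/J=\mu\,(-1+o(1)).
\end{align*}
Since $\sigma$ is real,
$$
\Re\big((\sigma_{\bar x}-\mu^2\sigma_x)\dot{\bar x}\big)=\Re\big(\sigma_x(\dot x-\mu^2\dot{\bar x})\big)=o(1).
$$
Hence $\frac{d}{dt}|\mu|^2=(-2+o(1))|\mu|^2$, and $|\mu|$ does not increase.

It remains to show that a trajectory starting in $U'$ cannot reach $|x|=8$. At a given instant write $\mu=re^{i\tau}$ and $x=e^{i\tau}(s_1+is_2)$, with any $\tau$ if $r=0$. The equation for $\dot x$ gives
\begin{equation}\label{eq:barrier}
\frac12\frac{d}{dt}|x|^2=\frac{s_1(-2s_1+o(1))}{1-r^2}+\frac{s_2(-2s_2+o(1))}{1+r^2}.
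\end{equation}
Moreover,
$$
b=e^{i\tau}\big((1-r^2)s_1+i(1+r^2)s_2\big)+o(1).
$$
Initially $|b|\le6+o(1)$, and $|b|$ does not increase by \eqref{eq:flow}. So $|s_2|\le7$ along the trajectory. At a point with $|x|=8$ we would have $s_1^2\ge15$. The first term of \eqref{eq:barrier} would then be at most $-29$ and the second at most $1$. Therefore no such point is reached.
\end{proof}

\begin{theorem}\label{th:Darboux}
There are an odd $\tilde a\in\mathcal O_3$ and an even $\tilde b\in\mathcal O_3$ satisfying \eqref{eq:norm} such that $\tilde a/\mu-1$ and $\tilde b-(x-\mu^2\bar x)$ are small in $C^9$, and
$$
\frac{d\tilde b\wedge d\tilde a}{\tilde a^2}=d\alpha_\sigma .
$$
\end{theorem}

\begin{proof}
On $U'$ define
$$
G=\int_0^\infty e^{-t}\,\rho\circ\Phi_t\,dt .
$$
In the local coordinates $(a,b)$, the map $\Phi_t$ is $(a,b)\mapsto(e^{-t}a,e^{-2t}b)$. Hence $G$ is holomorphic in these coordinates, and
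$$
\partial_a^i\partial_b^j(G-1)=\int_0^\infty e^{-(1+i+2j)t}\,\big(\partial_a^i\partial_b^j(\rho-1)\big)\circ\Phi_t\,dt .
$$
By \eqref{eq:der}, these functions are bounded for all $i,j$, and they are small for $i+j\le9$. By the chain rule, all derivatives of $G$ with respect to $x,\bar x,\mu$ are bounded on the convex set $U'$. Thus $G$ extends to an element of $\mathcal O_3$, and $G-1$ is small in $C^9$.

The flow commutes with $\mu\mapsto-\mu$ and preserves $\{\mu=0\}$. So $G$ is even and equals $1$ on $\{\mu=0\}$. Differentiating $G\circ\Phi_s=e^s\int_s^\infty e^{-t}\rho\circ\Phi_t\,dt$ at $s=0$ yields
$$
G+a\,\partial_aG+2b\,\partial_bG=\rho .
$$
Put $\tilde a=Ga$ and $\tilde b=G^2b$. Then
$$
d\tilde b\wedge d\tilde a=G^2\,(G+a\,\partial_aG+2b\,\partial_bG)\,db\wedge da=G^2\rho\,db\wedge da ,
$$
and the theorem follows from \eqref{eq:rho}.
\end{proof}

\begin{corollary}\label{cor:annulus}
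There is an odd $h\in C^\infty(A_5)$, small in $C^5$, such that $h|_{A_3}$ has a disc family with conformal factor $\sigma$ and with $\sup_x\|(u,v)\|_E$ small.
\end{corollary}

\begin{proof}
Let $\beta=(\tilde a,\tilde b)$. On $D_3\times\partial\Delta$ this map is constant along geodesics, and $\beta^*\Omega=d\alpha_\sigma$ is real. Consider the cross-section
$$
\Sigma=\left\{(x,\mu)=\left(\tfrac i2se^{i\tau},\,e^{i\tau}\right):|s|\le6\right\},
$$
which is invariant under $\mu\mapsto-\mu$. In the coordinates $(\phi,y)$, the restriction $\beta|_\Sigma$ is $C^9$-close to $(\tau,s)$. The part of its image over $A_5$ is therefore an $\iota$-invariant Lagrangian graph. It equals $P_h$ for an odd function $h$ that is small in $C^5$.

A straight line through a point of $D_1$ crosses $\Sigma$ transversally at a point with $|s|\le2$. So every geodesic of $g_\sigma$ through a point of $D_1$ meets $\Sigma$ at a point with $|s|<5/2$, without leaving $D_3$. Consequently $\beta(D_1\times\partial\Delta)$ lies in the part of $P_h$ over $A_3$.

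Finally, $\beta$ has the form \eqref{eq:disc} with
$$
u=\log(\tilde a/\mu),\qquad v=\tilde b/\tilde a-xe^\sigma\mu^{-1}+\mu\bar x .
$$
By \eqref{eq:norm}, $u(x,0)=-\sigma(x)$ and $v$ has no pole. The pair $(u,v)$ is small in $E$, because its boundary values are small in $C^9$.
\end{proof}

\section{Approximation by superintegrable metrics}

We next embed $\C^*\times\C$ in a surface that has many polynomial automorphisms, and use them to move the real sphere close to $P_h$.

\subsection{The complex sphere and its shears}

Let $Q=\{z\in\C^3:z_1^2+z_2^2+z_3^2=1\}$ and $S^2=Q\cap\R^3$. For a constant $\kappa\in(0,1/10)$, to be fixed below, the formulas
\begin{equation}\label{eq:embed}
z_1+iz_2=a(1-\kappa^2y^2),\qquad z_1-iz_2=a^{-1},\qquad z_3=\kappa y
\end{equation}
identify $\C^*\times\C$ with the open subset $\{z_1\neq iz_2\}$ of $Q$. The involution $\iota$ becomes $z\mapsto-z$. The Poisson bracket $\{\phi,y\}=1$ of $\Omega$ becomes
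\begin{equation}\label{eq:so3}
\{z_1,z_2\}=\kappa z_3,\qquad\{z_2,z_3\}=\kappa z_1,\qquad\{z_3,z_1\}=\kappa z_2 .
\end{equation}
The part of $S^2$ over $A_5$ is $P_{h_*}$, where
$$
h_*(y_1)=\frac12\int_0^{y_1}\log(1-\kappa^2s^2)\,ds .
$$

Let $\mathcal G$ be the group of polynomial automorphisms of $Q$ that preserve \eqref{eq:so3} and commute with $z\mapsto-z$.

\begin{lemma}\label{lem:shear}
Every odd polynomial function on $Q$ is a finite sum of polynomials whose Hamiltonian flows are complete and lie in $\mathcal G$.
\end{lemma}

\begin{proof}
On $Q$, an odd polynomial is a sum of homogeneous harmonic polynomials of odd degrees. The harmonic polynomials of degree $n$ form an irreducible $SO(3,\C)$-module. They are therefore spanned by the powers $\ell^n$, where $\ell=c\cdot z$ and $c\cdot c=0$.

The Hamiltonian vector field of $\ell$ is the linear map $L_c\colon z\mapsto\pm\kappa\,c\times z$. It preserves $\ell$ and satisfies $L_c^3=0$. Hence the flow of a multiple $\gamma\ell^n$ is
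$$
z\longmapsto\exp\big(t\gamma n\,\ell(z)^{n-1}L_c\big)z .
$$
This map is polynomial, and it is odd when $n$ is odd.
\end{proof}

We also need a classical criterion for polynomial convexity (cf.\ \cite{HW}).

\begin{lemma}\label{lem:convex}
A compact set $K\subset\C^3$ is polynomially convex if
\begin{equation}\label{eq:lip}
|\Im(z-z')|\le\tfrac12|\Re(z-z')|\qquad\text{for all }z,z'\in K .
\end{equation}
\end{lemma}

\begin{proof}
By Kirszbraun's theorem, $K$ lies in the graph $\{\Im z=Y(\Re z)\}$ of a $\frac12$-Lipschitz map $Y\colon\R^3\to\R^3$. Given $p\notin K$, put $c=\Re p+iY(\Re p)$ and $f(z)=\sum_j(z_j-c_j)^2$. Then $\Re f>0$ on $K\setminus\{c\}$, while $\Re f(p)\le0$, with equality only if $p=c$. Thus $\Re f(p)<\min_K\Re f$, and the entire function $e^{-f}$ separates $p$ from $K$.
\end{proof}

\subsection{Approximation of Lagrangian annuli}

\begin{definition}
A smooth odd function $h$ on $A_3$ is {\it spherical} if $P_h\subset\Psi(S^2)$ for some $\Psi\in\mathcal G$. Such a function is real-analytic.
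\end{definition}

\begin{proposition}\label{prop:approx}
There are $\kappa$ and $\varepsilon_1>0$ such that, for every odd $h\in C^\infty(A_5)$ with $\|h\|_{C^2}<\varepsilon_1$, the restriction $h|_{A_3}$ is a limit of spherical functions in $C^\infty(A_3)$.
\end{proposition}

\begin{proof}
Odd real-analytic functions are dense among the odd smooth ones. By a diagonal argument we may assume that $h$ is real-analytic near $A_5$. For $t\in[0,1]$ put
$$
h^t=(1-t)h_*+th,\qquad P^t=P_{h^t}.
$$

{\it Step 1: polynomial convexity.} Suppose first that $h=0$. Then $P^t$ is parametrised by the real variables $(\phi_1,z_3)$, with $|z_3|\le5\kappa$ and $\phi_2=\frac{1-t}2\log(1-z_3^2)$. By \eqref{eq:embed}, this parametrisation differs from $(\cos\phi_1,\sin\phi_1,z_3)$ by $O(\kappa)$ in the $C^1$ norm. For small $\kappa$, all the $P^t$ therefore satisfy \eqref{eq:lip} with the constant $1/4$. Once $\kappa$ is fixed, \eqref{eq:lip} persists for $\|h\|_{C^2}<\varepsilon_1$ if $\varepsilon_1$ is small. By Lemma \ref{lem:convex}, every compact subset of $P^t$ is then polynomially convex.

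{\it Step 2: a holomorphic Hamiltonian.} Each $P^t$ is a real-analytic totally real surface. So the function $i(h-h_*)(\phi_1,y_1)$ on $P^t$ extends to a holomorphic function $K_t$ near $P^t$. This extension is analytic in $t$, and it is odd by uniqueness. Let $\psi_t$ be the local flow of
$$
\dot\phi=\partial K_t/\partial y,\qquad \dot y=-\partial K_t/\partial\phi .
$$
By the Cauchy--Riemann equations, this is the real Hamiltonian system with positions $(\phi_1,y_1)$, momenta $(-y_2,\phi_2)$ and Hamiltonian $-\Im K_t$. The equality $\partial_th^t=\Im K_t$ on $P^t$ is its Hamilton--Jacobi equation. Hence $\psi_t$ carries points of $P^0$ to points of $P^t$ as long as they remain over $A_5$.

Take $\kappa$, and then $\varepsilon_1$, so small that the tangent planes of $P^t$ are close to $\R^2$ in the coordinates $(\phi,y)$. The holomorphic differential of $K_t$ along $P^t$ is then $O(\|h-h_*\|_{C^1})$. We may thus assume that the speed of the flow on $P^t$ is less than $1/2$. Let $S$ be the part of $P^0\subset S^2$ over $A_4$. Then $\psi_t$ is defined near $S$ for all $t\in[0,1]$. Moreover, $\psi_1$ embeds $S$ in $P_h$, and the projection of $\psi_1(S)$ contains $A_3$ in its interior.

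{\it Step 3: approximation by shears.} We follow the method of \cite{AL,FR}. Each $\psi_t(S)$ is polynomially convex and $\iota$-invariant, so it has arbitrarily small compact neighbourhoods in $Q$ with the same two properties. By compactness, there are a subdivision $0=t_0<\dots<t_n=1$ and $\iota$-invariant, compact, polynomially convex sets $V_k\subset Q$ such that, for $t\in[t_{k-1},t_k]$, the function $K_t$ is holomorphic near $V_k$ and $\psi_t(S)\subset\operatorname{int}V_k$. The last inclusions remain valid when $S$ is replaced by a small compact neighbourhood $V$.

By the Oka--Weil theorem, $K_t$ can be approximated uniformly on each $[t_{k-1},t_k]\times V_k$ by polynomials that are piecewise constant in $t$. Taking odd parts, we may assume that they are odd. By the Cauchy estimates and Gronwall's inequality, their time-one maps converge to $\psi_1$ uniformly on $V$. By Lemma \ref{lem:shear} and the Lie--Trotter product formula, each of these maps is in turn a uniform limit on $V$ of elements of $\mathcal G$.

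We obtain $\Psi_j\in\mathcal G$ with $\Psi_j\to\psi_1$ uniformly on $V$, and hence with all derivatives on $S$. For large $j$, the part of $\Psi_j(S)$ over $A_3$ is a graph, and these graphs converge smoothly to the part of $P_h$ over $A_3$. They are Lagrangian and $\iota$-invariant, because $\Psi_j\in\mathcal G$. They are thus of the form $P_{h_j}$, with $h_j$ spherical and $h_j\to h$ in $C^\infty(A_3)$.
\end{proof}

\subsection{The density theorem}

\begin{theorem}\label{th:main}
There is a neighbourhood $\mathcal U$ of $0$ in $C^\infty(D_1)$ such that every $\sigma\in\mathcal U$ is the limit in $C^\infty(D_1)$ of real-analytic functions $\sigma_j$ for which $g_{\sigma_j}$ is superintegrable.

More precisely, let $H$ be the energy of $g_{\sigma_j}$. This metric has homogeneous polynomial integrals $F_1,F_2,F_3$ of a common odd degree $N=N_j$. Their differentials are independent everywhere outside the zero section, and
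\begin{equation}\label{eq:alg}
F_1^2+F_2^2+F_3^2=(2H)^N,\qquad \{F_1,F_2\}=c\,(2H)^{\frac{N-1}2}F_3\quad\text{and cyclically},
\end{equation}
for a constant $c\neq0$.
\end{theorem}

\begin{proof}
Choose $\mathcal U$ so small that the function $h$ and the disc family of Corollary \ref{cor:annulus} satisfy the bounds in Propositions \ref{prop:stable} and \ref{prop:approx}. Proposition \ref{prop:approx} gives spherical functions $h_j\to h$ in $C^\infty(A_3)$. By Proposition \ref{prop:stable}, for large $j$ they have disc families $\beta_j$ with real-analytic conformal factors $\sigma_j\to\sigma$.

Let $P_{h_j}\subset\Psi_j(S^2)$ with $\Psi_j\in\mathcal G$, and put $f_k=z_k\circ\Psi_j^{-1}$ for $k=1,2,3$. By \eqref{eq:embed}, these are odd elements of $\C[a,a^{-1},y]$. They are real on $P_{h_j}$, and they embed it in $S^2$. By Proposition \ref{prop:metric}, the functions $f_k\circ\beta_j$ are the restrictions to $\{2H=1\}$ of polynomial integrals $F_k$ of a common odd degree $N$, and they define a submersion from this level to $S^2$. Homogeneity gives the independence of $dF_1,dF_2,dF_3$ and the first identity in \eqref{eq:alg}.

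On $\{2H=1\}$ the canonical symplectic form restricts to $\pm\frac12d\alpha_{\sigma_j}=\pm\frac12\beta_j^*\Omega$, the sign depending on conventions. The $f_k$ satisfy \eqref{eq:so3}. So on this level $\{F_1,F_2\}=cF_3$ and cyclically, with $c=\pm2\kappa$. The second identity follows by homogeneity.
\end{proof}

\begin{corollary}\label{cor:local}
Let $g$ be a smooth Riemannian metric on a surface. Every point has a closed disc neighbourhood on which $g$ is the $C^\infty$ limit of superintegrable metrics that are conformal to $g$ and real-analytic in isothermal coordinates.
\end{corollary}

\begin{proof}
Write $g=g_\sigma$ in an isothermal coordinate centred at the point. On $D_\delta$ this metric is homothetic to $g_{\sigma_\delta}$ on $D_1$, where $\sigma_\delta(x)=\sigma(\delta x)-\sigma(0)$. For small $\delta$ we have $\sigma_\delta\in\mathcal U$.
\end{proof}

\begin{corollary}
A continuous function on the space of $k$-jets of metrics on a surface that vanishes on the jets of all local superintegrable metrics vanishes identically.
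\end{corollary}

\begin{proof}
These jets are dense by Corollary \ref{cor:local}.
\end{proof}

\begin{corollary}
Let $V$ be a smooth potential on the Euclidean plane and let $\mathcal E>V(x_0)$. On some disc around $x_0$, the function $V$ is the $C^\infty$ limit of real-analytic potentials $V_j$ such that the flow of $\frac12|p|^2+V_j$ on the energy level $\mathcal E$ has two independent first integrals polynomial in $p$.
\end{corollary}

\begin{proof}
Apply Corollary \ref{cor:local} to $2(\mathcal E-V)|dx|^2$ and use the Maupertuis principle.
\end{proof}

\begin{remark}
The conclusion of Theorem \ref{th:main} cannot hold for all metrics on a disc. A hyperbolic closed geodesic persists under small perturbations. Along such a geodesic, the restriction of any first integral to the energy level has zero differential, so $dF_1,dF_2,dF_3$ cannot be independent there.
\end{remark}

\section{Conclusions and outlook}

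Superintegrable metrics on surfaces are locally dense, although by \cite{KM} even the integrable ones form a meagre set. The reason is that, for a nearly Euclidean metric, approximating the metric amounts to approximating a Lagrangian annulus, and the polynomial automorphisms of the complex sphere are numerous enough to do this.

Our proof gives no estimate of the degree $N$ in terms of the accuracy. It also leaves open whether the theorem holds for every simple metric on a disc. The closeness to the Euclidean metric was used in an essential way in the symplectic normalisation and in the proof of polynomial convexity. Finally, Proposition \ref{prop:approx} suggests a global question, which we have not treated: are the superintegrable metrics dense among the Zoll metrics on the sphere?

\appendix
\section*{Appendix: proof of Lemma \ref{lem:solve}}

We expand functions on the unit tangent bundle in Fourier modes, $u=\sum_ku_k$ with $u_k$ proportional to $\mu^k$. Let $\Pi$ be the projection onto the odd positive modes. By \eqref{eq:X}, $X=\eta_++\eta_-$, where $\eta_\pm$ shifts the mode by $\pm1$. The vector field $X_\perp=[X,\partial_\tau]=-i(\eta_+-\eta_-)$ is the horizontal lift of a unit normal to the velocity.

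Let $\gamma_{x,\tau}(t)$ denote the unit speed geodesics of $g_\sigma$. For $\sigma$ near $0$, those starting in $D_9$ have no conjugate points for $0<t\le20$, and they have left $D_9$ for good at $t=20$. In particular $(D_9,g_\sigma)$ is {\it simple}: it is non-trapping, has no conjugate points, and has strictly convex boundary.

Fix a cut-off function $\chi$ that equals $1$ on $D_8$ and is supported in the interior of $D_9$. For a function $w$ supported over $\operatorname{supp}\chi$, let $-Rw$ be its integral along the geodesic flow for $0\le t\le20$. Then $XRw=w$ over $D_9$. If $w$ has only even non-negative modes, comparison of modes gives
$$
X\Pi Rw=w-\eta_+(Rw)_{-1}.
$$
For a function $\psi$ of $x$ alone, we also have $\psi=\eta_-(R\psi)_1+\eta_+(R\psi)_{-1}$. Therefore
$$
2X\Pi R\psi=\psi+W\psi,\qquad W\psi:=-i\,(X_\perp R\psi)_0 .
$$
We use the following theorem of Pestov and Uhlmann \cite{PU} (see also \cite[Ch.~9]{PSU}): {\it on a simple surface, $W$ extends to an operator mapping $L^2$ functions to smooth functions.}

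We also need $W$ to be small. Let $J_1,J_2$ solve the scalar Jacobi equation along $\gamma_{x,\tau}$ with initial data $(1,0)$ and $(0,1)$, and let $\nu$ be the positive unit normal along this geodesic. Then
$$
X_\perp\big[\psi(\gamma_{x,\tau}(t))\big]=\pm J_1\,d\psi(\nu),\qquad
\partial_\tau\big[\psi(\gamma_{x,\tau}(t))\big]=J_2\,d\psi(\nu).
$$
Write $J_1/J_2=t^{-1}+\zeta(x,\tau,t)$. The function $\zeta$ is smooth for $0\le t\le20$, because $J_2/t$ is smooth and positive there and agrees with $J_1$ at $t=0$. It tends to $0$ in $C^\infty$ as $\sigma\to0$. Integrating by parts in $\tau$ gives
$$
W\psi(x)=\pm\frac{i}{2\pi}\int_0^{20}\!\!\int_0^{2\pi}\partial_\tau\zeta(x,\tau,t)\;\psi(\gamma_{x,\tau}(t))\,d\tau\,dt .
$$
Consequently, for $\sigma$ near $0$, the operator $\chi W$ has norm at most $1/2$ on the Banach space of $C^{m+2}$ functions supported in $\operatorname{supp}\chi$.

Now let $f\in\mathcal H_9$ be odd. The function $w=\chi e^{-\sigma}f/\mu$ has only even non-negative modes. By a Neumann series, we solve
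$$
\psi+\chi W\psi=\chi\,\eta_+(Rw)_{-1}
$$
in that Banach space, with $\|\psi\|_{C^{m+2}}\le C\|f\|_{C^{m+3}}$. The solution is smooth, because $W\psi$ is smooth. Put $v=\Pi R(w+2\psi)$. Over $D_8$ we obtain
$$
Xv=w-\eta_+(Rw)_{-1}+\psi+W\psi=e^{-\sigma}f/\mu .
$$
The function $v$ has only odd positive modes, so it extends to an odd element of $\mathcal H_8$, and $\Xi v=f$. Summing Fourier series shows that $\Pi$, followed by the holomorphic extension, loses at most two derivatives. Hence $\|v\|_{C^m}\le C\|f\|_{C^{m+3}}$, with $C$ independent of $\sigma$ near $0$. \qed

\end{document}
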